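\documentclass[oneside,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\Sp}{\mathcal{S}p}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\Sn}{\mathbb{S}_n}
\newcommand{\iExt}{\mathcal{E}xt}
\newcommand{\iTor}{\mathcal{T}or}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\Ind}{Ind}
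\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{assumption}[thm]{Assumption}

\begin{document}
\title[Finite chromatic homotopy theory is algebraic when $2p-2\geq n^2+n$]{Finite chromatic homotopy theory is algebraic exactly when $2p-2\geq n^2+n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a $p$-local Landweber exact homology theory $E$ of height $n\geq 2$, we show that compact $E$-local spectra and compact differential $E_*E$-comodules have equivalent homotopy $k$-categories if and only if $2p-2\geq n^2+n+k-1$. Outside this range, neither compact nor arbitrary $E$-local spectra have any algebraic model.
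\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E$ be a $p$-local Landweber exact homology theory of height $n$. The Adams--Novikov spectral sequence approximates the $\infty$-category $\Sp_E$ of $E$-local spectra by the abelian category of $E_*E$-comodules. Two numbers govern the quality of this approximation. One is $2p-2$, the spacing of the degrees in which $BP_*BP$ is non-zero. The other is $n^2+n$, the homological dimension of the category of comodules when $p>n+1$.

When the first number is large compared to the second, $\Sp_E$ has the same homotopy category as the derived $\infty$-category $\cD(E_*E)$ of differential comodules. This was proved at height one and odd primes by Bousfield \cite{Bou}, and was predicted for $2p-2>n^2+n$ by Franke \cite{Fra}. Barthel, Schlank and Stapleton proved an asymptotic form \cite{BSS}. Pstr\k{a}gowski obtained an equivalence $h_k\Sp_E\simeq h_k\cD(E_*E)$ of homotopy $k$-categories for $p>n^2+n+1+\frac{k}{2}$ \cite{Pst}. The best known range is
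\[
2p-2\geq n^2+n+k,
\]
due to Patchkoria and Pstr\k{a}gowski \cite{PP}. In a smaller range, Barkan has made the equivalence symmetric monoidal \cite{Bar}.

Much less is known in the other direction. Roitzheim showed that $h\Sp_E$ is rigid when $n=1$ and $p=2$ \cite{Roi}, and Schwede showed that the $p$-local stable homotopy category is never algebraic \cite{Sch}. The existence of exotic models for $2p-2\leq n^2+n$ is listed as an open problem in \cite{Ish}, and we know of no earlier result on it when $p>n+1$.

In this note we find the exact range in which compact $E$-local spectra are algebraic. It is one step larger than the range above.

\subsection{Statement of results}

We write $(-)^\omega$ for the subcategory of compact objects. A stable $\infty$-category is \emph{algebraic} if it admits a $\Z$-linear structure, that is, if it underlies a pretriangulated dg-category. For example, $\cD(E_*E)$ is algebraic.

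\begin{thm}[\ref{thm:positive}, \ref{thm:negative}]
\label{thm:main}
Let $E$ be a $p$-local Landweber exact homology theory of height $n\geq 2$ and let $k\geq 1$. Then the following are equivalent:
\begin{enumerate}
\item $2p-2\geq n^2+n+k-1$,
\item there is an equivalence $h_k\Sp_E^\omega\simeq h_k\cD(E_*E)^\omega$,
\item there is an equivalence $h_k\Sp_E^\omega\simeq h_k\cD$ for some algebraic stable $\infty$-category $\cD$.
\end{enumerate}
\end{thm}

In particular, $h\Sp_E^\omega\simeq h\cD(E_*E)^\omega$ exactly when $2p-2\geq n^2+n$. This equivalence is new when $2p-2=n^2+n$, which happens for
\[
(n,p)=(3,7),\ (4,11),\ (7,29),\ (8,37),\ (11,67),\ (12,79),\ \ldots
\]
At every larger prime we gain one categorical level over \cite{PP}, and no further level can be gained. The equivalence in $(3)$ is not assumed to respect homology, suspension or triangles.

For arbitrary $E$-local spectra we obtain the following.

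\begin{thm}[\ref{cor:phantom}, \ref{cor:big}]
\label{thm:mainbig}
Let $n,k\geq 1$.
\begin{enumerate}
\item If $2p-2<n^2+n+k-1$, then $h_k\Sp_E$ is not equivalent to the homotopy $k$-category of any algebraic stable $\infty$-category. In particular, $h\Sp_E\not\simeq h\cD(E_*E)$ whenever $2p-2<n^2+n$.
\item If $2p-2=n^2+n$ and $n\geq 2$, then $h\Sp_E$ and $h\cD(E_*E)$ are equivalent modulo phantom maps. In particular, their isomorphism classes of objects are in bijection.
\end{enumerate}
\end{thm}

Thus the quadratic growth of the prime in \cite{Pst,PP,Bar} is necessary. For example, there is no algebraic model at height $3$ and the prime $5$.

We do not settle everything. For non-compact objects, \textbf{Theorem \ref{thm:mainbig}} and \cite{PP} decide all cases except $2p-2=n^2+n+k-1$, and we do not know whether $h_k\Sp_E\simeq h_k\cD(E_*E)$ there. We do not claim that the new equivalence at $2p-2=n^2+n$ is triangulated. Finally, our construction of equivalences does not apply at height one.

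\subsection{Overview of the approach}

The construction of the equivalence has three steps:
\begin{enumerate}
\item reduce to finding a Bousfield splitting in the sense of \cite{Pst}, that is, a functorial realization of comodules valued in a homotopy $k$-category,
\item observe that in the new case there is a single obstruction, with coefficients in the top $\Ext$-group,
\item show that the obstruction vanishes, by d\'evissage along the socle filtration.
\end{enumerate}
The first step uses filtered ring spectra, as in \cite{Bar}. The last is modelled on d\'evissage for topological Hochschild homology \cite{Dun}, and its input is a calculation with Gross--Hopkins duality.

To rule out algebraic models, we observe that a homotopy $k$-category determines which modules with $k+1$ commuting automorphisms are realizable. We then
\begin{enumerate}
\item find a multiple of the generator of $\THH_{2p-1}(\Z)$ which is not the trace of a twisted endomorphism of any module realizable in spectra,
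\item use that this generator lifts to $K_{2p-1}(\Z)$ to write the same class as such a trace in any algebraic model.
\end{enumerate}
The second step multiplies the lift by a class in negative $K$-theory. We construct that class in the appendix, following an idea of Levy and Sosnilo \cite{LS}.

\subsection{Notation and conventions}

We put $q=2p-2$ and $d=n^2+n$. A graded object is \emph{sparse} if it is concentrated in degrees divisible by $q$. The $\infty$-categories $\Sp_E$ and $\cD(E_*E)$ depend only on $p$ and $n$ \cite{HS05}, so we take $E=E(n)$. We write $E_n$ for Morava $E$-theory, $\Sn$ for the stabilizer group and $\mathbb{G}_n=\Sn\rtimes\mathrm{Gal}(\F_{p^n}/\F_p)$.

Mapping spectra are denoted by $\hom$ and Pontryagin duals by $(-)^\vee$. A spectrum is \emph{$m$-connective} if its homotopy vanishes below degree $m$. Ring spectra are $\mathbb{E}_1$, modules are left modules, and $K$-theory is non-connective.

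We will often use the following standard fact. Let $X$ be a connective module over a connective ring $A$, and suppose that $\pi_0A\otimes_AX$ is represented by finitely generated projectives in degrees $0,\ldots,c$. Then $X$ is built from finitely many projective cells of dimensions $0,\ldots,c$. In particular, $X$ is perfect, and $\hom_A(X,-)$ lowers connectivity by at most $c$.

\section{The top Ext-group of comodules}
\label{sec:ext}

In this section we describe $\Ext^d$ between finitely generated comodules. We denote the category of these by $\cB$, and we write $\Sigma$ for the internal shift.

\begin{assumption}
In \S\S\ref{sec:ext}--\ref{sec:splitting} we assume that $n\geq 2$ and $q\geq d$. This implies that $p>n+1$.
\end{assumption}

Put $H^s(N)=\bigoplus_t\Ext^s(\Sigma^tE_*,N)$. We will use the following known results.

\begin{enumerate}
\item[(a)] The category of comodules has homological dimension at most $d$ \cite{Pst,PP}. Every $M\in\cB$ has a finite filtration by shifts of the comodules $E_*/I_l$, where $0\leq l\leq n$ \cite{HS05}. Hence the simple comodules are the shifts of $K(n)_*=E_*/I_n$.
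\item[(b)] We have $H^s(v_l^{-1}E_*/I_l)=0$ for $s>l^2$. If $N$ is $I_n$-power torsion, then
\[
W(\F_{p^n})\otimes H^s(N)\cong H^s(\Sn;\pi_*E_n\otimes_{E_*}N).
\]
The group $\Sn$ is an orientable Poincar\'e duality group of dimension $n^2$. See \cite[Chapter 6]{Rav} and \cite{Str}.
\item[(c)] The Pontryagin dual of $\pi_*E_n/I_n^\infty$ is equivariantly isomorphic to a shift of $\pi_*E_n$ twisted by the determinant $\Sn\to\Z_p^\times$ \cite{HG,Str}.
\end{enumerate}

The next argument is close to that of Culver and Zhang \cite{CZ}, who also study top cohomology modulo $I_{n-1}$ by means of (c).

\begin{lemma}
\label{lem:det}
We have $H^{n^2+1}(E_*/I_{n-1})=0$.
\end{lemma}

\begin{proof}
By (b), this group is $H^{n^2}(E_*/(I_{n-1},v_{n-1}^\infty))$. Up to a shift, the coefficients are the annihilator of $I_{n-1}$ in $E_*/I_n^\infty$. By Poincar\'e duality and (c), it is therefore enough to show that there is no non-zero homogeneous element
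\[
f\in\pi_*E_n/I_{n-1}=\F_{p^n}[[x]][u^{\pm1}]
\]
on which $\Sn$ acts through a non-trivial character $\chi\colon\Sn\to\F_p^\times$. Here we use that the determinant is non-trivial modulo $p$.

We first check that all invariants of $\F_{p^n}((x))$ are constant. Otherwise, the fixed field has finite index, so an open subgroup of $\Sn$ acts trivially. Its elements lift to automorphisms of the deformation over $\F_{p^n}[[x]]$, whose endomorphism ring thus has rank $n^2$ over $\Z_p$. This is impossible, since the generic fibre has height $n-1$.

Now suppose that $f$ exists. Dividing by a power of the invariant element $v_{n-1}=xu^{p^{n-1}-1}$, we may assume that $f$ is a unit, say of degree $t$. Then $f^{(p-1)|v_{n-1}|}v_{n-1}^{-(p-1)t}$ is an invariant of $\F_{p^n}((x))$ of valuation $-(p-1)t$. Hence $t=0$, and reducing $f$ modulo $x$ shows that $\chi$ is trivial.
\end{proof}

\begin{lemma}
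\label{lem:vanishing}
If $l<n$ and $s\geq d-l$, then $H^s(E_*/I_l)=0$.
\end{lemma}

\begin{proof}
We use descending induction on $l$. The case $l=n-1$, $s=n^2+1$ is \textbf{Lemma \ref{lem:det}}. In every other case $H^{s-1}(E_*/I_{l+1})=0$, by induction or by (b). Thus $v_l$ acts injectively on $H^s(E_*/I_l)$, and this group embeds into $H^s(v_l^{-1}E_*/I_l)=0$.
\end{proof}

We write $\soc M$ for the sum of the simple subcomodules of $M$, and we put $e=\sum_{i<n}|v_i|$.

\begin{prop}
\label{prop:top}
Let $M,N\in\cB$.
\begin{enumerate}
\item The group $\Ext^d(M,N)$ is finite, and it vanishes if $\soc M=0$.
\item If $S$ is simple, then $\Ext^d(M,S)^\vee\cong\Hom(S,\Sigma^eM)$, naturally in $M$.
\end{enumerate}
\end{prop}

\begin{proof}
Resolving $M$ by dualizable comodules gives a spectral sequence from $H^s(\iExt^t(M,N))$ to $\Ext^{s+t}(\Sigma^*M,N)$, where $\iExt$ is taken over $E_*$. Since $E_*$ is regular, $\iExt^t(M,N)$ vanishes after localizing at $I_l$ for $l<t$. Its filtration therefore involves only $E_*/I_l$ with $l\geq t$. By \textbf{Lemma \ref{lem:vanishing}}, the spectral sequence vanishes for $t<n$ and $s+t\geq d$, and it also vanishes for $t>n$. We deduce that $\Ext^d(M,N)$ is the degree zero part of
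\[
H^{n^2}(\iExt^n(M,N)).
\]
The comodule $\iExt^n(M,N)$ has finite length, so this is a finite group.

Let $M[I_n]\subseteq M$ be the annihilator of $I_n$. The Koszul complex gives $\iTor_n(M,K(n)_*)\cong\Sigma^eM[I_n]$. This is an isomorphism of comodules, because $\iTor_n(K(n)_*,K(n)_*)$ has rank one and so is a shift of $K(n)_*$. Hence
\[
\iExt^n(M,S)\cong\mathcal{H}om_{K(n)_*}(\Sigma^eM[I_n],S),
\]
and $(2)$ follows from Poincar\'e duality. If $\soc M=0$, then $M[I_n]=0$, so $\iExt^n(M,K(n)_*)=0$. As $\iExt^n(M,-)$ is right exact, Nakayama's lemma gives $\iExt^n(M,N)=0$.
\end{proof}

\begin{cor}
\label{cor:T}
The bimodule $T(M,N)=\Ext^d(\Sigma^qM,N)$ on $\cB$ takes finite values and has the following properties:
\begin{enumerate}
\item $T(M,N)=0$ if $\soc M=0$,
\item $T(S,S)=0$ if $S$ is simple,
\item the map $T(M/\soc M,\soc N)\to T(M,N)$ is zero.
\end{enumerate}
\end{cor}

\begin{proof}
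The first property is part of \textbf{Proposition \ref{prop:top}}. For the second, $T(S,S)$ is dual to $\Hom(S,\Sigma^{e+q}S)$, and $0<e+q<|v_n|$ because $n\geq 2$ and $p\geq 3$. For the third, note that for simple $S$ the map $T(M/\soc M,S)\to T(M,S)$ is dual to
\[
\Hom(\Sigma^{-e-q}S,M)\to\Hom(\Sigma^{-e-q}S,M/\soc M),
\]
which is zero.
\end{proof}

\section{Reduction to a Bousfield splitting}

In this section we show that a functorial realization of comodules gives an equivalence with the algebraic model, with no loss of categorical level. Here and in the next section we put $k=q+1-d$.

We first pass to modules over a ring spectrum. Every comodule is a finite sum of shifts of sparse ones, and $\cB$ is essentially small. Hence there is a sparse injective comodule $J$ such that each $M\in\cB$ has a resolution of length at most $d$ by retracts of finite sums of shifts of $J$. Put $M^*=\bigoplus_t\Hom(\Sigma^tM,J)$, a graded module over the sparse ring $\cE_*=J^*$.

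For $M\in\cB$, the chosen resolution becomes a resolution of $M^*$ by finitely generated projectives. It shows that
\begin{equation}
\label{eq:ext}
\Ext^s_{\cE_*}(M^*,N^*)\cong\Ext^s(N,M)
\end{equation}
for every comodule $N$.

\begin{lemma}
\label{lem:modules}
There is a ring spectrum $\cE$ with homotopy ring $\cE_*$ such that $\Sp_E^\omega$ is opposite to the $\infty$-category of $\cE$-modules with homotopy of the form $M^*$, where $M\in\cB$. The same holds for $\cD(E_*E)^\omega$, with $\cE$ replaced by the dg-ring $\cE_*$ with zero differential.
\end{lemma}

\begin{proof}
In both $\infty$-categories, homology $H$ is conservative and each injective comodule lifts to an object representing $\Hom(H(-),J)$ \cite{PP}. An object is compact if and only if its homology lies in $\cB$. Indeed, this is sufficient by the Adams spectral sequence. It is necessary since every object is a filtered colimit of objects with finitely generated homology.

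Let $\cE$ be the endomorphism ring of the lift of $J$. In $\cD(E_*E)$ the lift is $J$ with zero differential, so its endomorphism ring is the dg-ring $\cE_*$. The functor $\hom(-,J)$ identifies the thick subcategory generated by $J$ with $\Perf(\cE)^{op}$. This subcategory contains the compact objects, as these have finite Adams resolutions.

Conversely, a module with homotopy $M^*$ is perfect, so it is $\hom(X,J)$ for some $X$. By (\ref{eq:ext}), the isomorphism $M^*\cong(HX)^*$ comes from a map $HX\to M$. This map is an isomorphism, since the shifts of $J$ cogenerate.
\end{proof}

A graded spectrum $X=(X^j)_{j\in\Z}$ is \emph{connective} if each $X^j$ is $j$-connective. We write $\pi_iX$ for the graded group $(\pi_{i+j}X^j)_j$, and we regard $\cE_*$ as a discrete graded ring spectrum.

\begin{defin}
Let $A$ be a connective graded ring spectrum with $\pi_0A=\cE_*$. We denote by $\cM(A)$ the opposite of the $\infty$-category of connective $A$-modules $X$ such that $\cE_*\otimes_AX$ is discrete and of the form $M^*$ with $M\in\cB$. We write $H\colon\cM(A)\to\cB$ for the conservative functor $X\mapsto M$.
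\end{defin}

\begin{lemma}
\label{lem:connectivity}
Let $A\to A'$ be a map of such rings which is the identity on $\pi_0$ and has $m$-connective fibre, where $m\geq d$. Then $\cM(A)\to\cM(A')$ is essentially surjective, and the induced maps of mapping spectra have $(m-d)$-connective fibres.
\end{lemma}

\begin{proof}
The modules in question have cells in dimensions $0,\ldots,d$. If $C$ is the fibre of $A\to A'$, then the fibre on mapping spectra is $\hom_A(X,C\otimes_AY)$, which is $(m-d)$-connective. For connective $Y$, the map $Y\to A'\otimes_AY$ is onto on $\pi_i$ for $i\leq m$. Hence attaching maps of cells can be lifted one at a time.
\end{proof}

We will apply this to four rings. For a graded ring $A$, let $A[\tau]$ be the free filtered ring on $A$, so that $A[\tau]^j=\bigoplus_{l\geq j}A^l$. Define
\begin{itemize}
\item $W=(\tau_{\geq j}\cE)_j$, the Whitehead tower of $\cE$,
\item $W^{alg}=\cE_*[\tau]$, the Whitehead tower of the dg-ring $\cE_*$,
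\item $W^s$, the graded subring of $W$ formed by the weights divisible by $q$,
\item $U=W^s[\tau]$.
\end{itemize}
Since $\cE_*$ is sparse, all four have $\pi_0=\cE_*$, and $W^s\to\cE_*$ has $q$-connective fibre.

A connective filtered module has discrete associated graded exactly when it is the Whitehead tower of its colimit. Thus \textbf{Lemma \ref{lem:modules}} gives
\[
\cM(W)\simeq\Sp_E^\omega,\qquad\cM(W^{alg})\simeq\cD(E_*E)^\omega.
\]
An object of $\cM(W^s)$ amounts to $q$ compact spectra, each with homology in one residue class of degrees modulo $q$. A section of $H\colon h_k\cM(W^s)\to\cB$ is therefore a Bousfield splitting.

\begin{prop}
\label{prop:reduction}
If $H\colon h_k\cM(W^s)\to\cB$ has a section, then $h_k\Sp_E^\omega\simeq h_k\cD(E_*E)^\omega$.
\end{prop}

\begin{proof}
There are three maps of graded rings out of $U$. The counit gives $U\to W$, the truncation $W^s\to\cE_*$ gives $U\to W^{alg}$, and killing $\tau$ gives $U\to W^s$.

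In weight $j$, the group $\pi_iU$ is a sum of copies of $\pi_{i+j}\cE$, one for each multiple $l$ of $q$ with $j\leq l\leq i+j$. The three maps are respectively the sum, the projection onto the copy $l=i+j$, and the projection onto the copy $l=j$. It follows that for $V=W$ and for $V=W^{alg}$, the map
\[
U\to V'=W^s\times_{\cE_*}V
\]
is onto on all homotopy groups and bijective on $\pi_i$ for $i\leq q$. Its fibre is thus $(q+1)$-connective, and $h_k\cM(U)\simeq h_k\cM(V')$ by \textbf{Lemma \ref{lem:connectivity}}.

The functor $\cM(V')\to\cM(W^s)\times_{\cB}\cM(V)$ is fully faithful, since tensoring with a module preserves the pullback square defining $V'$. It is essentially surjective by \textbf{Lemma \ref{lem:connectivity}}: objects of $\cM(V)$ lift to $\cM(V')$, and isomorphisms in $\cB$ lift to $\cM(W^s)$.

As $\cB$ is an ordinary category, $h_k$ preserves fibre products over it. We obtain equivalences
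\[
h_k\cM(W^s)\times_{\cB}h_k\cM(W)\simeq h_k\cM(U)\simeq h_k\cM(W^s)\times_{\cB}h_k\cM(W^{alg})
\]
over $h_k\cM(W^s)$. Pulling back along the section gives the result.
\end{proof}

\section{The Bousfield splitting}
\label{sec:splitting}

In this section we construct the required section and deduce the first half of the main theorem. We write $\cX=\cM(W^s)$.

For $X,Y\in\cX$, let $F(X,Y)$ be the fibre of $\hom(X,Y)\to\RHom(HX,HY)$. It is exact in each variable. By the proof of \textbf{Lemma \ref{lem:connectivity}} and (\ref{eq:ext}), it is $(k-1)$-connective, and
\[
\pi_{k-1}F(X,Y)\cong T(HX,HY).
\]
Since $\RHom(HX,HY)$ has no positive homotopy, $h_k\cX\to\cB$ is a square-zero extension of additive $\infty$-categories by the bimodule $T$ placed in degree $k-1$.

Such extensions are classified by topological Hochschild cohomology, naturally in the category and in the bimodule \cite[\S 7.4.1]{HA}. We thus have a class
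\[
\kappa\in\THH^{k+1}(\cB;T),
\]
which vanishes if and only if there is an additive section.

\begin{thm}
\label{thm:splitting}
The class $\kappa$ vanishes.
\end{thm}

\begin{proof}
Let $\cB_r\subseteq\cB$ consist of those comodules whose largest subcomodule of finite length has Loewy length at most $r$. Since $T$ takes finite values, $\THH^*(\cB;T)$ is the Pontryagin dual of $\THH_*(\cB;T^\vee)$. The latter commutes with filtered unions, so it suffices to show that $\kappa$ vanishes on each $\cB_r$. We use induction on $r$. The case $r=0$ is \textbf{Corollary \ref{cor:T}}(1).

We also note that $\kappa$ vanishes on semisimple comodules. By \textbf{Corollary \ref{cor:T}}(2), there is a section over each isotypic subcategory, and we may take the direct sum of these.

Let $r\geq 1$. For $M\in\cB_r$, write $M'=\soc M$ and $M''=M/M'$, so that $M''\in\cB_{r-1}$. Let $\cY$ be the $\infty$-category of arrows $X'\to X$ in $\cX$ whose homology is the inclusion $M'\to M$ for some $M\in\cB_r$. The cofibre $X''$ of such an arrow lies in $\cX$. The functor $\cY\to\cB_r$ is essentially surjective by \textbf{Lemma \ref{lem:connectivity}}.

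Given a second arrow $Y'\to Y$ with homology $N'\to N$, there is a fibre sequence
\[
\hom(X'',Y')\to\hom_{\cY}(X,Y)\to\hom(X',Y')\times\hom(X'',Y'').
\]
It maps to the analogous sequence for the arrows of comodules. The middle term of the latter has no positive homotopy, and its $\pi_0$ is $\Hom(M,N)$ because the socle is functorial. Taking fibres, we see that $h_k\cY\to\cB_r$ is a square-zero extension by a bimodule $\widetilde{T}$ in degree $k-1$, which fits into an exact sequence
\[
T(M'',N')\to\widetilde{T}(M,N)\xrightarrow{\ g\ }T(M',N')\oplus T(M'',N'')\to 0.
\]
Let $\widetilde{\kappa}$ be the class of this extension.

The functor $(X'\to X)\mapsto X$ induces a map $f\colon\widetilde{T}\to T$ with $f_*\widetilde{\kappa}=\kappa|_{\cB_r}$. By \textbf{Corollary \ref{cor:T}}(3), $f$ vanishes on the image of $T(M'',N')$, so it factors through $g$. The two components of $g_*\widetilde{\kappa}$ are the pullbacks of $\kappa$ along $M\mapsto M'$ and $M\mapsto M''$. The first vanishes because $M'$ is semisimple, and the second by induction. Hence $\kappa|_{\cB_r}=0$.
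\end{proof}

\begin{thm}
\label{thm:positive}
If $n\geq 2$ and $1\leq k\leq 2p-1-n^2-n$, then $h_k\Sp_E^\omega\simeq h_k\cD(E_*E)^\omega$.
\end{thm}

\begin{proof}
It is enough to treat the largest $k$, where this follows from \textbf{Proposition \ref{prop:reduction}} and \textbf{Theorem \ref{thm:splitting}}.
\end{proof}

\begin{cor}
\label{cor:phantom}
If $n\geq 2$ and $2p-2\geq n^2+n$, then $h\Sp_E$ and $h\cD(E_*E)$ are equivalent modulo phantom maps.
\end{cor}

\begin{proof}
Both are compactly generated, and their categories of compact objects are essentially countable. By Brown--Adams representability \cite{Nee}, the quotient of each by phantom maps is the $\Ind$-completion of the homotopy category of compact objects. These agree by \textbf{Theorem \ref{thm:positive}}.
\end{proof}

\section{An obstruction in topological Hochschild homology}

In this section we find a Hochschild class which cannot be the trace of an endomorphism of a realizable module. From now on, $p$ and $n\geq 1$ are arbitrary.

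Let $\mu\subset\Z_p^\times$ be the group of $(p-1)$-st roots of unity, which is central in $\mathbb{G}_n$. Put $G=\mathbb{G}_n/\mu$ and $P=E_n^{h\mu}$. Then $P$ is a retract of $E_n$, it is sparse and $q$-periodic, and $\pi_*\End(P)$ is the twisted completed group ring $P_*[[G]]$. Define
\[
R=\tau_{\geq0}\End(P),\qquad\Lambda=\pi_0R=P_0[[G]],\qquad\Lambda_q=\pi_qR.
\]
The ring $\Lambda$ is noetherian, torsion-free and profinite, and its topology is defined by its radical. For these facts, see \cite{HS99,Str}.

Fix $r\geq 0$ and put
\[
\Gamma=\Z^r,\qquad L=\Lambda[\Gamma],\qquad c=d+r.
\]
Let $\mathfrak{n}\subset L$ be generated by the radical of $\Lambda$ and the augmentation ideal of $\Gamma$. An $L$-module is \emph{torsion} if each element is killed by a power of $\mathfrak{n}$. Let $\widehat{\Lambda}_q$ be the $\mathfrak{n}$-adic completion of $\Lambda_q[\Gamma]$, and let $\II$ be its continuous Pontryagin dual. This is an $L$-bimodule which is torsion as a left module, and $\II^\vee=\widehat{\Lambda}_q$.

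\begin{lemma}
\label{lem:gorenstein}
If $M$ is a finite torsion $L$-module, then $\Ext^i_L(M,L)$ and $\Tor_i^L(\II,M)$ vanish for $i\neq c$.
\end{lemma}

\begin{proof}
The second group is dual to $\Ext_L^i(M,\widehat{\Lambda}_q)$, and $\widehat{\Lambda}_q$ is isomorphic to the completion of $L$ as a left module. By Shapiro's lemma we may replace $G$ by a uniform open subgroup $G_0$, and then $M$ by the residue field. We now compute $\Ext$ in three stages. The ring $P_0$ is regular local of dimension $n$, while $G_0$ and $\Gamma$ are Poincar\'e duality groups of dimensions $n^2$ and $r$. Each stage is therefore concentrated in one degree, and these degrees add up to $c$.
\end{proof}

B\"okstedt showed that the positive homotopy groups of $\THH(\Z)$ are $\THH_{2i-1}(\Z)=\Z/i$, and that the trace
\[
K_{2p-1}(\Z)\to\THH_{2p-1}(\Z)=\Z/p
\]
is surjective for every prime $p$; see \cite{Rog}. We fix $\lambda\in K_{2p-1}(\Z)$ with non-zero trace, and we denote this trace by $\lambda$ as well.

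\begin{prop}
\label{prop:obstruction}
There is a class $w\in\THH_1(L;\II)$ such that $\lambda w$ is not in the image of
\[
\THH_{2p}(R[\Gamma];\II)\to\THH_{2p}(L;\II).
\]
Moreover, $w$ lifts to $\THH_1(A;\II)$ for every connective ring $A$ with $\pi_0A=L$.
\end{prop}

\begin{proof}
Let $L^e=L\otimes_\Z L^{op}$. For $A$ as in the statement, consider the $L^e$-module
\[
\Theta_A=L^e\otimes_{A\otimes A^{op}}A\simeq L\otimes_{\Z\otimes A}L.
\]
Then $\THH(A;\II)\simeq\II\otimes_{L^e}\Theta_A$. We have $\Theta_L\simeq L\otimes_\Z\THH(\Z)$, and the action of $\THH(\Z)$ on $\THH(L;\II)$ comes from its action on $\Theta_L$. As $\pi_1\Theta_L=0$, the map $\Theta_A\to\Theta_L$ has $1$-connective fibre. This proves the last claim.

For $A=L$ and $A=R[\Gamma]$, the first positive homotopy group of $\Z\otimes A$ is $H_q(A;\Z)$. Hence the first positive homotopy group of $\Theta_A$ is $\pi_{2p-1}\Theta_A\cong H_q(A;\Z)$. The Postnikov tower of $R$ gives an exact sequence of $\Lambda$-bimodules
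\begin{equation}
\label{eq:hurewicz}
0\to\Lambda_q\to H_q(R;\Z)\to\Lambda/p\to0,
\end{equation}
where $\Lambda/p=H_q(\Lambda;\Z)$. The same holds after adjoining $\Gamma$. Since $\pi_{2p}\Theta_L=0$, the cofibre of $\Theta_{R[\Gamma]}\to\Theta_L$ is $2p$-connective with bottom homotopy group $\Lambda_q[\Gamma]$. Truncating and completing, we obtain a map
\[
\theta\colon\Theta_L\to\Sigma^{2p}\,\II^\vee.
\]
It defines a character of $\THH_{2p}(L;\II)$ which vanishes on the image of $\THH_{2p}(R[\Gamma];\II)$. The character $w\mapsto\theta(\lambda w)$ of $\THH_1(L;\II)$ corresponds in the same way to the composite
\[
\Sigma^{2p-1}\Theta_L\xrightarrow{\ \lambda\ }\Theta_L\xrightarrow{\ \theta\ }\Sigma^{2p}\,\II^\vee.
\]
We must show that this composite is not null.

Suppose that it is, so that $\lambda$ lifts to the fibre of $\theta$. Take $\pi_{2p-1}$ and apply the augmentation of $\Gamma$. This gives an element $t\in H_q(R;\Z)$ which commutes with $\Lambda$ and maps to a non-zero element of $\F_p\subset\Lambda/p$ in (\ref{eq:hurewicz}). Then $pt$ lies in $\Lambda_q$ and commutes with the central element $1+p\in G$. Conjugation by this element multiplies $\Lambda_q$ by the scalar $(1+p)^{\pm(p-1)}\neq1$. Since $\Lambda_q$ is torsion-free, $pt=0$.

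On the other hand, consider the unital map $BP\to R$ given by an orientation of $P$. In $H_q(BP;\Z)$ there is a class $t_1$ with $pt_1=v_1$, and it generates the quotient $\F_p$. Hence $t=at_1+x$ with $a$ prime to $p$ and $x\in\Lambda_q$, and so $av_1+px=0$. This is a contradiction, since $v_1$ is not divisible by $p$ in $P_q$, and hence not in $\Lambda_q$.
\end{proof}

\section{Non-realizable modules}

In this section we show that the class $\lambda w$ is a trace over any $\Z$-algebra with enough finite modules.

Choose a descending cofinal sequence of uniform open normal subgroups $G_a\subset\mathbb{G}_n$, and identify them with their images in $G$. Choose also a cofinal tower of generalized Moore spectra $S/\mathfrak{b}_a$ of type $n$ \cite{HS99}. The cyclic $\Lambda$-modules
\[
M_a=\Lambda\otimes_{P_0[[G_a]]}P_0/\mathfrak{b}_a
\]
are finite and form a tower. They have finite projective dimension, because $P_0[[G_a]]$ has finite global dimension.

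\begin{assumption}
\label{ass:algebra}
In this section, $R'$ is a connective $\Z$-algebra with $\pi_0R'=\Lambda$ such that
\begin{enumerate}
\item each $\pi_iR'$ is zero or is the bimodule $\Lambda$ twisted by an automorphism,
\item there is a tower of perfect $R'$-modules $Q'_a$ such that $\Lambda\otimes_{R'}Q'_a$ is the tower $M_a$.
\end{enumerate}
\end{assumption}

Put $A=R'[\Gamma]$, and write $\overline{X}=L\otimes_AX$ for an $A$-module $X$. If $\gamma_1,\ldots,\gamma_r$ is the basis of $\Gamma$, define
\[
Q_a=Q'_a\otimes_\Z\Z[\Gamma]/((\gamma_1-1)^a,\ldots,(\gamma_r-1)^a).
\]
Let $\cT\subseteq\Perf(A)$ be the thick subcategory generated by the $Q_a$. Let $\cP\subseteq\cT$ consist of those $X$ for which $\overline{X}$ is discrete.

For $X\in\cT$, the homotopy groups of $X$, $\overline{X}$ and $\II\otimes_AX$ are torsion, and those of $\overline{X}$ are finite. By \textbf{Lemma \ref{lem:gorenstein}}, objects of $\cP$ have cells in dimensions $0,\ldots,c$. By the same lemma, if $X\in\cT$ is $m$-connective, then $\II\otimes_AX$ is $(m+c)$-connective.

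\begin{lemma}
\label{lem:torsion}
Let $N$ be an $A$-module with torsion homotopy groups. Then evaluation at the generator gives an equivalence $\varinjlim_a\hom_A(Q_a,N)\simeq N$, and $N$ belongs to $\Ind(\cT)$. In particular, $\THH(\cT;\II)\simeq\THH(A;\II)$.
\end{lemma}

\begin{proof}
The functors $\hom_A(Q_a,-)$ have uniformly bounded amplitude, so for the first claim we may assume that $N$ is discrete. The colimit is then $\varinjlim_a\RHom_L(\overline{Q}_a,N)$, which we compute in three stages. Over $P_0$ and over $\Z[\Gamma]$ we get the local cohomology of a torsion module. Over $G$ we get $\varinjlim_aH^*(G_a;N)$. In each case the answer is $N$ in degree zero.

Let $N'\to N$ be the universal map from an object of $\Ind(\cT)$. Its cofibre has torsion homotopy and is right orthogonal to the $Q_a$, so it vanishes by the first claim. Finally, $\II\otimes_A-$ takes values in $\Ind(\cT)$, and so the last claim is the cyclic invariance of the trace.
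\end{proof}

If $X$ is a perfect $A$-module, then a map $\xi\colon X\to\Sigma^{-2p}\,\II\otimes_AX$ has a trace $\tr(\xi)\in\THH_{2p}(A;\II)$. The trace is natural in $A$ and additive in cofibre sequences of such pairs $(X,\xi)$.

\begin{prop}
\label{prop:trace}
Suppose that $c\geq 2p+1$. Then for every $w\in\THH_1(A;\II)$ there is a pair $(X,\xi)$ with $X\in\cP$ and $\tr(\xi)=\pm\lambda w$.
\end{prop}

\begin{proof}
Put $b=c-2p-1\geq0$ and consider the bimodule
\[
B(X,Y)=\hom_A(X,\Sigma^{-2p-1}\,\II\otimes_AY)
\]
on $\cT$. We will apply \textbf{Theorem \ref{thm:width}} to the opposite of $\cT$, which has the same $K$-theory and $\THH$.

To check its hypotheses, let $X\in\cP$ and let $N$ be an $m$-connective module with torsion homotopy. Then $\hom_A(X,N)$ is $(m-c)$-connective. By \textbf{Lemma \ref{lem:torsion}}, there is a map $Q_a^{\oplus s}\to X$ which is onto on $\pi_0$, and its fibre lies in $\cP$. By the same lemma, increasing $a$ makes any given class in $\pi_i\hom_A(X,N)$ with $i<m$ restrict to zero. Take $N=Y$ and $N=\Sigma^{-2p-1}\II\otimes_AY$, where $Y\in\cP$. We find that on $\cT^{op}$ the bimodule $\hom$ is $0$-connective of width $c$, and $B$ is $b$-connective of width $c$.

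Since $1-2p\leq2b+2-c$, the trace
\[
K_{1-2p}(\cT^+)\to\THH_{1-2p}(\cT;\Sigma B)=\THH_1(A;\II)
\]
is surjective. Choose a preimage $x$ of $w$. As $\cT^+$ is $\Z$-linear and the trace is multiplicative \cite{BGT}, the class $\lambda x\in K_0(\cT^+)$ has trace $\lambda w$. It is represented by a pair $(X,\xi)$ with $X\in\cT$.

It remains to make $\overline{X}$ discrete. Suppose that its lowest and highest non-zero homotopy groups are in degrees $m<m'$. Choose a map $Q=\Sigma^mQ_a^{\oplus s}\to X$ which is onto on $\pi_m$. The target of $\xi$ is $(m+b+1)$-connective, so after increasing $a$ the composite with $\xi$ is null. We obtain a map of pairs $(Q,0)\to(X,\xi)$. Its cofibre has the same trace, and the reduction of the cofibre is concentrated in degrees $m+1,\ldots,m'$. Repeating this finitely many times and then shifting gives the result.
\end{proof}

\begin{thm}
\label{thm:nonrealizable}
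If $d+r\geq2p+1$, then there is an $X\in\cP$ such that $\overline{X}$ is not of the form $L\otimes_{R[\Gamma]}Z$ for any connective $R[\Gamma]$-module $Z$.
\end{thm}

\begin{proof}
Lift the class $w$ of \textbf{Proposition \ref{prop:obstruction}} to $\THH_1(A;\II)$, and choose $(X,\xi)$ as in \textbf{Proposition \ref{prop:trace}}. Suppose that $\overline{X}\simeq L\otimes_{R[\Gamma]}Z$. Then $Z$ is perfect, and
\[
\hom_A(X,\II\otimes_AX)\simeq\hom_L(\overline{X},\II\otimes_L\overline{X})\simeq\hom_{R[\Gamma]}(Z,\II\otimes_{R[\Gamma]}Z).
\]
Thus $\xi$ determines a twisted endomorphism of $Z$. Its trace lifts $\pm\lambda w$ to $\THH_{2p}(R[\Gamma];\II)$, which is a contradiction.
\end{proof}

\begin{rem}
Taking $r=0$ and $R'=\Lambda$ shows that if $n^2+n>2p$, then some finite $\Lambda$-module is not $P^0(Y)$ for any spectrum $Y$ with sparse $P$-cohomology. In contrast, all comodules are realizable when $n^2+n<2p$ and $p>n+1$ \cite{Pst}.
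\end{rem}

\section{Non-existence of algebraic models}

In this section we complete the proof of the main theorem. Suppose that $\cD$ is an algebraic stable $\infty$-category and that
\[
\Phi\colon h_k\Sp_E^\omega\to h_k\cD
\]
is an equivalence. We will extract from $\Phi$ a $\Z$-algebra satisfying \textbf{Assumption \ref{ass:algebra}}.

Identify $h\cD$ with the additive category $\cK=h\Sp_E^\omega$. In particular, $\cD$ is idempotent complete. An object $Y$ of $\Sp_E$ or of $\Ind(\cD)$ restricts to an additive functor $yY\colon\cK^{op}\to\mathrm{Ab}$. We say that $Y\in\Sp_E$ and $Y'\in\Ind(\cD)$ \emph{correspond} if $yY\cong yY'$. We need two general results.

\begin{enumerate}
\item[(a)] An object $Y$ is \emph{pure-injective} if it receives no non-zero phantom maps. The functor $y$ is an equivalence from pure-injective objects to injective functors, and $[Z,Y]\cong\Hom(yZ,yY)$ for all $Z$ when $Y$ is pure-injective \cite[\S 1]{Kra}.
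\item[(b)] Since $\cK$ is essentially countable, every object of $\Ind(\cD)$ corresponds to some $E$-local spectrum \cite{Nee}.
\end{enumerate}

The spectrum $P$ is pure-injective, because $E_n$ is a shift of the Brown--Comenetz dual of its monochromatic layer \cite{Str}. Let $P'\in\Ind(\cD)$ be the corresponding pure-injective object, so that $[P',P']=\Lambda$. Although $\Phi$ need not commute with suspension, we have the following, by an argument going back to Heller \cite{Hel}.

\begin{lemma}
\label{lem:shift}
For every $i\in\Z$, the objects $\Sigma^iP$ and $\Sigma^iP'$ correspond.
\end{lemma}

\begin{proof}
Let $Y$ be a shift of $P$ and let $Y'$ be the corresponding pure-injective object. It suffices to show that $\Sigma Y$ and $\Sigma Y'$ correspond. A phantom map $Z\to Y/p$ is adjoint to a phantom map $\Sigma^{-1}Z/p\to Y$, so $Y/p$ is pure-injective. Hence
\[
yY\xrightarrow{\ p\ }yY\to y(Y/p)\to y\Sigma Y\xrightarrow{\ p\ }y\Sigma Y\to\cdots
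\]
is an injective resolution of the kernel of $p$ on $yY$.

This resolution is minimal. Otherwise, the identity of some non-zero summand would factor through a differential. If that differential is $p$, we get a non-zero idempotent in $p\Lambda$. If not, the summand is common to shifts of $Y$ and of $Y/p$, and we get a non-zero idempotent of $\Lambda$ killed by $p^2$. Both are impossible.

The same argument applies to $Y'$. The two minimal resolutions are isomorphic, and so $y\Sigma Y\cong y\Sigma Y'$.
\end{proof}

Let $\cE'=\End(P')$ and $R'=\tau_{\geq0}\cE'$; these are $\Z$-algebras. By \textbf{Lemma \ref{lem:shift}}, $\cE'$ is sparse and has a unit of degree $q$. Thus $R'$ satisfies the first part of \textbf{Assumption \ref{ass:algebra}}. Moreover, for $Y\in\cK$ we have $P^0(Y)\cong P'^0(\Phi Y)$ naturally as $\Lambda$-modules, and $P^*(Y)$ is sparse if and only if $P'^*(\Phi Y)$ is.

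For the second part, consider the spectra
\[
Y_a=D(S/\mathfrak{b}_a)\otimes E_n^{h(\mu G_a)},
\]
where $D$ is the Spanier--Whitehead dual and the fixed points are those of \cite{DH}. They form a direct system. The cohomology $P^*(Y_a)$ is sparse, and $P^0(Y_a)$ is the tower $M_a$. Each $Y_a$ is $K(n)$-local with finite $E_n$-cohomology in each degree. By \cite[\S 8]{HS99}, it is compact in $\Sp_E$ and the functor $yY_a$ takes finite values. In particular, $Y_a$ and $\Phi Y_a$ are pure-injective.

Put $Q'_a=\tau_{\geq0}\hom(\Phi Y_a,P')$. Its homotopy is $\pi_*R'\otimes_\Lambda M_a$, so $\Lambda\otimes_{R'}Q'_a\simeq M_a$ and $Q'_a$ is perfect. This verifies \textbf{Assumption \ref{ass:algebra}}.

Now consider the exact functor
\[
\Psi=\hom_{R'}(-,P')\colon\Perf(R')^{op}\to\Ind(\cD).
\]
It lands in the thick subcategory generated by $P'$, and $\hom(\Psi Q,P')\simeq\cE'\otimes_{R'}Q$.

\begin{lemma}
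\label{lem:compact}
The functor $\Psi$ takes the thick subcategory generated by the $Q'_a$ into $\cD$.
\end{lemma}

\begin{proof}
The evaluation map $\Phi Y_a\to\Psi Q'_a$ is an isomorphism on $P'^*$. Let $Z'$ be its fibre and let $Z\in\Sp_E$ correspond to $Z'$. By (a) and \textbf{Lemma \ref{lem:shift}}, $P^*(Z)=0$, so $Z$ is $K(n)$-acyclic. Hence
\[
[Z',\Phi Y_a]\cong[Z,Y_a]=0,
\]
and $\Phi Y_a$ is a retract of $\Psi Q'_a$. It follows that $Z'$ lies in the thick subcategory generated by $P'$. As $P'^*(Z')=0$, we get $Z'=0$. Thus $\Psi Q'_a\simeq\Phi Y_a$ lies in $\cD$.
\end{proof}

We can now prove the second half of the main theorem.

\begin{thm}
\label{thm:negative}
Let $n,k\geq1$ and suppose that $n^2+n+k\geq2p$. Then $h_k\Sp_E^\omega$ is not equivalent to the homotopy $k$-category of an algebraic stable $\infty$-category.
\end{thm}

\begin{proof}
Suppose that $\Phi$ exists and take $r=k+1$, so that $d+r\geq2p+1$. Let $X$ be the $R'[\Gamma]$-module given by \textbf{Theorem \ref{thm:nonrealizable}}, and let $M$ be the finite $L$-module $\overline{X}$.

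Regard $X$ as a local system of $R'$-modules on the torus $B\Gamma$. Its fibre lies in the thick subcategory generated by the $Q'_a$. By \textbf{Lemma \ref{lem:compact}}, $\Psi X$ is a local system on $B\Gamma$ with values in $\cD$. Its $P'$-cohomology is sparse, and equal to $M$ in degree zero.

Applying $\Phi^{-1}$ gives a map from $B\Gamma$ to the space of objects of $h_k\Sp_E^\omega$. This space is the $k$-truncation of the space of objects of $\Sp_E^\omega$. Since $B\Gamma$ is a complex of dimension $k+1$, the map lifts to a local system $Y\colon B\Gamma\to\Sp_E^\omega$.

The cohomology $P^*(Y)$ is sparse and $P^0(Y)\cong M$ as an $L$-module. Therefore $Z=\tau_{\geq0}\hom(Y,P)$ is an $R[\Gamma]$-module with homotopy $\pi_*R\otimes_\Lambda M$. Hence $L\otimes_{R[\Gamma]}Z\simeq M$, contrary to the choice of $X$.
\end{proof}

\begin{cor}
\label{cor:big}
If $n^2+n+k\geq2p$, then $h_k\Sp_E$ is not equivalent to the homotopy $k$-category of an algebraic stable $\infty$-category.
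\end{cor}

\begin{proof}
Compactness can be tested in the homotopy category, and the compact objects of a triangulated category with coproducts form a thick subcategory. An equivalence would therefore restrict to one excluded by \textbf{Theorem \ref{thm:negative}}.
\end{proof}

\appendix

\section{Traces in categories of finite width}

In this appendix we show that the trace from $K$-theory is onto in low degrees, which may be negative. The method is to trade one unit of cohomological dimension for one suspension. It is due to Levy and Sosnilo \cite{LS}; we give a direct proof of the version with coefficients that we need.

Let $\cT$ be a small stable $\infty$-category. A \emph{bimodule} is a biexact functor $B\colon\cT^{op}\times\cT\to\Sp$. We identify it with a cocontinuous endofunctor of $\Ind(\cT)$, so that $B(X,Y)=\hom(X,BY)$ makes sense for all $X,Y\in\Ind(\cT)$.

The pairs $(X,\xi\colon X\to\Sigma BX)$ with $X\in\cT$ form a stable $\infty$-category \cite{HNS}. Let $\cT^+$ be the thick subcategory generated by the pairs $(X,0)$. We have
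\begin{equation}
\label{eq:sqz}
\hom((X,0),(Y,0))\simeq\hom(X,Y)\oplus B(X,Y).
\end{equation}
The Dennis trace, followed by composition with $\xi$, gives a natural map
\[
\tr\colon K(\cT^+)\to\THH(\cT^+)\to\THH(\cT;\Sigma B).
\]
It sends the class of $(X,\xi)$ to the trace of $\xi$.

Fix a full subcategory $\cP\subseteq\cT$ which contains $0$, is closed under extensions, and generates $\cT$ as a thick subcategory. An \emph{inflation} is a map in $\cP$ whose cofibre lies in $\cP$.

\begin{defin}
A bimodule $B$ is \emph{$b$-connective of width $c$} if for all $X,Y\in\cP$
\begin{enumerate}
\item the spectrum $B(X,Y)$ is $(b-c)$-connective,
\item each class in $\pi_iB(X,Y)$ with $i<b$ is killed by some inflation $Y\to Y'$.
\end{enumerate}
\end{defin}

\begin{thm}
\label{thm:width}
Let $b,c\geq0$. Suppose that $\hom$ is $0$-connective of width $c$ and that $B$ is $b$-connective of width $c$. Then
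\[
\tr\colon K_m(\cT^+)\to\THH_m(\cT;\Sigma B)
\]
is surjective for $m\leq2b+2-c$.
\end{thm}

The proof will use some large objects. Choose an uncountable regular cardinal $\aleph$ exceeding the sizes of $\cT$ and $B$. Let $\cF\subseteq\Ind(\cT)$ consist of the objects with a continuous well-ordered filtration, of length less than $\aleph$, whose quotients lie in $\cP$. This class is closed under extensions and countable sums. We write $Y/Q$ for the cofibre of a map $Q\to Y$.

\begin{lemma}
\label{lem:cells}
Under the hypotheses of \textbf{Theorem \ref{thm:width}}, let $Y\in\cF$.
\begin{enumerate}
\item Every map $C\to Y$ with $C\in\cT$ factors through a map $Q\to Y$ with $Q\in\cP$ and $Y/Q\in\cF$.
\item Let $N\in\Ind(\cT)$. If $\hom(X,N)$ is $m$-connective for all $X\in\cP$, then $\hom(Y,N)$ is $m$-connective.
\item There is a map $Y\to J$ with $J/Y\in\cF$ such that $\hom(X,J)$ is connective and $B(X,J)$ is $b$-connective for all $X\in\cF$.
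\end{enumerate}
\end{lemma}

\begin{proof}
We prove $(1)$ for the stages $Y_\alpha$ of the filtration, by induction. Limit stages follow from compactness of $C$. Given $C\to Y_{\alpha+1}$, let $C'$ be the fibre of $C\to Y_{\alpha+1}/Y_\alpha$. Factor $C'\to Y_\alpha$ through some $Q'$ as in the statement, and put $Q=C\sqcup_{C'}Q'$. Then $Q$ is an extension of $Y_{\alpha+1}/Y_\alpha$ by $Q'$, and $Y_{\alpha+1}/Q\simeq Y_\alpha/Q'$.

For $(2)$, a nullhomotopy of a class of degree less than $m$ can be extended along the filtration of $Y$, as all obstruction groups vanish.

For $(3)$, let $X\in\cP$. By $(1)$, each class in $\pi_*\hom(X,Y)$ or $\pi_*B(X,Y)$ comes from some $Q\in\cP$ over $Y$. If its degree is negative, respectively less than $b$, then it is killed by pushing out along an inflation $Q\to Q'$. The small object argument now produces a $J$ which works for all $X\in\cP$. By $(2)$, it works for all $X\in\cF$.
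\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:width}]
Suppose first that $c=0$. By (\ref{eq:sqz}), $\cT^+$ is, up to idempotent completion, a filtered union of $\infty$-categories $\Perf(A\oplus N)$, where $A$ is a connective ring and $N$ is a $b$-connective bimodule. By the Dundas--Goodwillie--McCarthy theorem, the relative $K$-theory of $A\oplus N\to A$ agrees with its relative topological cyclic homology. The latter has a complete filtration with quotients
\[
\THH(A;(\Sigma N)^{\otimes_Ai})_{hC_i},\qquad i\geq1,
\]
and the trace is the projection to the first of these; see \cite{DGM,LM,Ras}. The other quotients are $(2b+2)$-connective, which gives the claim.

Now let $c\geq1$. Let $\cW\subseteq\Ind(\cT)$ be the thick subcategory generated by $\cF$, and put $\cT_1=\cW/\cT$. The formula
\[
B_1(X,Y)=\varinjlim_{C\in\cT_{/Y}}B(X,Y/C)
\]
defines a bimodule on $\cW$ which vanishes if $X$ or $Y$ lies in $\cT$, so it descends to $\cT_1$. The same formula applied to $\hom$ computes mapping spectra in $\cT_1$.

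It then follows from (\ref{eq:sqz}) that $\cT^+\to\cW^+\to\cT_1^+$ is a localization sequence up to idempotent completion. By localization for $K$-theory and for $\THH$ with coefficients, the trace gives a map of fibre sequences
\[
\begin{array}{ccccc}
K(\cT^+)&\to&K(\cW^+)&\to&K(\cT_1^+)\\
\downarrow&&\downarrow&&\downarrow\\
\THH(\cT;\Sigma B)&\to&\THH(\cW;\Sigma B)&\to&\THH(\cT_1;\Sigma B_1).
\end{array}
\]
The functor $X\mapsto\bigoplus_{\mathbb{N}}X$ preserves $\cW$ and commutes with $B$, so $\THH(\cW;\Sigma B)=0$ by the Eilenberg swindle. Hence the trace for $\cT$ is onto in degree $m$ if the trace for $\cT_1$ is onto in degree $m+1$. By induction, it is enough to verify the hypotheses for $\cT_1$ with width $c-1$.

By \textbf{Lemma \ref{lem:cells}}(1), if $X\in\cP$ and $Y\in\cF$, then $\hom(X,Y)$ is $(-c)$-connective and $B(X,Y)$ is $(b-c)$-connective. Let $\cF_1\subseteq\cF$ consist of those $Y$ for which both bounds hold with $c-1$ in place of $c$, for all $X\in\cP$. This class is closed under extensions. Moreover, if $Y'\to Y\to Y''$ is a cofibre sequence in $\cF$ and $Y\in\cF_1$, then $Y''\in\cF_1$.

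In particular, the objects $J$ and $J/Y$ of \textbf{Lemma \ref{lem:cells}}(3) lie in $\cF_1$. Thus the essential image $\cP_1$ of $\cF_1$ generates $\cT_1$.

Let $X,Y\in\cF_1$. By \textbf{Lemma \ref{lem:cells}}(1), each class in $\pi_iB_1(X,Y)$ is represented in $\pi_iB(X,Y/Q)$ for some $Q\in\cP$ with $Y/Q\in\cF_1$. By \textbf{Lemma \ref{lem:cells}}(2), this group vanishes for $i<b+1-c$. If $i<b$, the class is killed by a map $Y/Q\to J$ as in \textbf{Lemma \ref{lem:cells}}(3). This map is an inflation in $\cP_1$, and its source is equivalent to $Y$ in $\cT_1$. The same arguments apply to $\hom$.

Finally, every extension of $X$ by $Y$ in $\cT_1$ is classified by a map $X\to\Sigma(Y/Q)$ in $\cW$. It is therefore the image of an object of $\cF_1$, and so $\cP_1$ is closed under extensions.
\end{proof}

\end{document}
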